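# The Polterovich–Shelukhin conjecture for projective hypersurfaces, and infinite Hofer diameter when $b_1>0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polterovich and Shelukhin conjectured that every closed symplectic manifold has Hamiltonian diffeomorphisms arbitrarily far, in Hofer's metric, from all autonomous ones. We prove this for every closed symplectic manifold that contains a suitable pair of Lagrangian submanifolds, with no assumption on $\pi_1$, $[\omega]$ or $c_1$. This covers all smooth projective hypersurfaces of degree at least three other than cubic surfaces. Our maps are also far from all maps with roots of all orders. Separately, we prove that every closed symplectic manifold with nonzero first Betti number has infinite Hofer diameter.

## 1. Introduction

Let $(M^{2n},\omega)$ be closed and connected, and let $d$ be Hofer's metric on $\mathrm{Ham}(M)$. Write $\mathrm{Aut}$ for the set of autonomous maps and $\mathrm{Pow}_k$ for the set of $k$-th powers. Grunder and Serraille [GS] showed that the inclusion $\mathrm{Aut}\subset\bigcap_k\mathrm{Pow}_k$ is always strict. Their motivation was the following conjecture ([PS16]; Problem 22 in [MS]).

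**Conjecture (Polterovich–Shelukhin).** For every $M$, $\ \sup_\varphi d(\varphi,\mathrm{Aut})=\infty$.

It strengthens the conjecture that $\mathrm{Ham}(M)$ has infinite diameter (Problem 20 in [MS]), which is also open.

### Previous results

The Polterovich–Shelukhin conjecture is known in these cases:

- surfaces of genus at least four [PS16], and their products with other manifolds [PS16, PSS, Zh];
- surfaces of genus two and three [Ch], the torus [Kh], and, very recently, the sphere [PS26];
- symplectically aspherical manifolds containing two Lagrangian tori that meet once, under an atoroidality condition and a freeness condition in $\pi_1(M)$, such as injectivity of $\mathbb Z^n*\mathbb Z^n\to\pi_1(M)$ (Wang [Wa]).

In dimension greater than two, all these proofs use non-contractible orbits. To my knowledge no simply connected example of dimension greater than two was known.

Infinite diameter is known for surfaces (Lalonde–McDuff, Polterovich), for symplectically aspherical manifolds (Schwarz, Ostrover), under various conditions on quantum cohomology (Entov–Polterovich, McDuff and others), and when some nonconstant autonomous Hamiltonian has no nonconstant contractible periodic orbits (Usher). See [Mc, Us] for accounts, and [Ma, Su] for further criteria via the spectral norm.

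### New results

A closed connected manifold has **even type** if it is diffeomorphic to $N\times S^{k_1}\times\dots\times S^{k_l}$, where $N$ is orientable and nonpositively curved (possibly a point), $l\ge0$, and the $k_i\geq 3$ are odd. Tori, orientable surfaces of positive genus and odd-dimensional spheres are examples.

An **even pair** in $M$ consists of two Lagrangian submanifolds $L,L'$ of even type that meet transversally in a nonempty set, with all intersection points of the same sign.

**Theorem A.** *Let $M$ be any closed symplectic manifold containing an even pair $L,L'$. Let $F,G\ge0$ be any smooth functions with zero sets $L$ and $L'$, and put $\varphi_\tau=\varphi_G^\tau\varphi_F^\tau$. Then*
$$d(\varphi_\tau,\mathrm{Aut})\ \ge\ d\Big(\varphi_\tau,\bigcap_k\mathrm{Pow}_k\Big)\longrightarrow\infty\qquad(\tau\to\infty).$$
*More precisely, given a prime $p$ and $C>0$, for every large $\tau$ there is $j$ with $d(\varphi_\tau,\mathrm{Pow}_{p^j})\ge C$.*

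**Corollary B.** *The Polterovich–Shelukhin conjecture holds for:*

1. *every closed symplectic four-manifold containing a closed orientable Lagrangian surface of genus at least two;*
2. *every closed $M^{2n}$, $n$ odd, containing two Lagrangian spheres that meet transversally in one point;*
3. *every closed $M$ containing a Lagrangian torus that meets a Lagrangian torus or sphere transversally in one point;*
4. *every smooth hypersurface of degree at least three in $\mathbb{CP}^{n+1}$, other than a cubic surface, with the Fubini–Study form. More generally, it holds for every smooth intersection of a projective manifold $Y^{n+1}\subset\mathbb{CP}^N$ with a hypersurface of degree at least $3$ (at least $4$ if $n=2$).*

Thus the conjecture holds for quartic K3 surfaces, for cubic and quintic threefolds, and for all hypersurfaces of general type.

**Theorem C.** *If $M$ is any closed symplectic manifold with $b_1(M)>0$, then $\mathrm{Ham}(M)$ has infinite Hofer diameter. In fact, the additive group $C_c^\infty(0,1)$ with the norm $\max f-\min f$ embeds isometrically as a subgroup. If $M$ is semipositive, the spectral diameter is infinite too.*

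Both conjectures remain open in general. Theorem A does not recover the sphere or products with an arbitrary factor. Unlike [PS16, Wa], it does not give unbounded distance from $\mathrm{Pow}_k$ for one fixed $k$.

### Method

Our obstruction to taking roots is the loop rotation operator of [PS16], together with their idea of cyclotomic divisibility. Our model maps are linked twist maps, as in [PS16, Wa]. The difficulty is to control Floer differentials of large energy in an arbitrary manifold.

To do so we take a direct limit of Floer homologies over the Novikov ring, as in Varolgunes' relative symplectic cohomology [Va]. The support is time-dependent and alternates between $L$ and $L'$. At small energy this limit can be computed locally (compare [GV]), and we show that it lies in a single parity. Parity then rules out all differentials of higher energy.

Theorem C is independent of this. It follows from a dimension count for Varolgunes' Mayer–Vietoris sequence on cyclic covers.

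## 2. The obstruction

We use the convention $\iota_{X_H}\omega=-dH$, and Hamiltonians are 1-periodic in time. Let
$$\Lambda_0=\Big\{\sum a_iq^{s_i}:\ a_i\in\mathbb Q,\ 0\le s_i\to\infty\Big\},$$
and let $\Lambda$ be its fraction field. Fix a compatible almost complex structure.

We use the following standard Floer theory. It is classical for semipositive $M$. In general it rests on virtual techniques over $\mathbb Q$ [Pa], in the form used in [Va]; see also [BX]. For loop rotation see [PS16, Sg].

**(F1)** If $\varphi^1_H$ is nondegenerate, $CF(H)$ is the free $\Lambda_0$-module on the 1-periodic orbits in all homotopy classes. It is $\mathbb Z/2$-graded by the sign of $\det(1-d\varphi_H^1)$. For $H\le H'$ there is a continuation map $CF(H)\to CF(H')$, canonical and functorial up to chain homotopy. Differentials, continuation maps and chain homotopies count Floer cylinders $u$ of monotone homotopies with weight $q^{E(u)}$, where
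$$E(u)=\int u^*\omega+\int H_{\rm out}(\gamma_{\rm out})\,dt-\int H_{\rm in}(\gamma_{\rm in})\,dt\ \ge\ \int|\partial_su|^2 .$$

**(F2)** The continuation map from $H$ to $H+c(t)$, $c\geq 0$, is multiplication by $q^{\int c}$. If $H\le H'$ agree near the graph of an orbit $\gamma$, continuation sends $\gamma$ to $\gamma$ plus terms with positive powers of $q$.

**(F3)** Put $H^{(m)}_t=mH_{mt}$. Rotation of loops by $1/m$, followed by continuation of the auxiliary data, is a chain map of $CF(H^{(m)})$. It induces a $\mathbb Z/m$-action on the homology of $CF(H^{(m)})/q^E$ for each $E>0$. This action commutes with the continuation maps coming from $H\le H'$. If $H=Q^{(l)}$, it is the restriction of the $\mathbb Z/lm$-action.

**(F4)** This $\mathbb Z/m$-module depends, up to isomorphism, only on $\varphi^1_H$. Indeed, a Hamiltonian loop $g_t$ acts by $\gamma(t)\mapsto g_{mt}\gamma(t)$, which preserves energies and commutes with rotation.

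Fix a prime $p$. Call $H$, or $\varphi=\varphi^1_H$, **generic** if $\varphi^p$ is nondegenerate. Put
$$\mathsf F_E(H)=H_*\big(CF(H^{(p)})/q^E\big),$$
let $R$ be the generator of the $\mathbb Z/p$-action, and define
$$w(\varphi)=\sup\{s\ge0:\ q^s(R-1)\mathsf F_E(H)\ne0\text{ for some }E\},\qquad \sup\emptyset=0 .$$

**Lemma 1.** *If $\varphi$ is generic and $m=p^j>\#\mathrm{Fix}(\varphi^p)$, then $w(\varphi)\le 2p\,d(\varphi,\mathrm{Pow}_m)$.*

*Proof.* Generic elements are dense in $\mathrm{Pow}_m$. Let $\psi$ be one of them, generated by $K=Q^{(m)}$, and let $D>p\,d(\varphi,\psi)$. Then $\varphi$ is generated by some $H$ with $K\le H\le K+c(t)$ and $p\int c=D$. We obtain $R$-equivariant maps $\mathsf F_E(K)\rightleftarrows\mathsf F_E(H)$ whose two composites are $q^D$.

Let $\mathcal N=q^D(R-1)\mathsf F_E(K)$ and $g=\#\mathrm{Fix}(\varphi^p)$. Since $\Lambda_0$ is a valuation ring, it is coherent, and finitely generated submodules of $\Lambda_0^g$ are free of rank at most $g$. The module $\mathcal N$ is a finitely generated subquotient of $\mathsf F_E(H)$, hence of $\Lambda_0^g$. So it is generated by $g$ elements.

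By (F3), $R=S^m$ for an automorphism $S$ of $\mathsf F_E(K)$. On $\mathcal N$ we have
$$1+S^m+\dots+S^{(p-1)m}=0 .$$
This polynomial in $S$ is cyclotomic, of degree $(p-1)m>g$. The reduction of $\mathcal N$ modulo the maximal ideal of $\Lambda_0$ has $\mathbb Q$-dimension at most $g$, and it is a vector space over a number field of degree greater than $g$. It therefore vanishes, and $\mathcal N=0$ by Nakayama's lemma. Hence $q^{2D}(R-1)\mathsf F_E(H)=0$ for every $E$. ∎

It remains to make $w$ large.

## 3. Floer theory at low energy

### A neighbourhood of the pair

Let $P=L\cap L'$. Near each point of $P$ choose Darboux coordinates with $\omega=dy\wedge dx$, $L=\{y=0\}$ and $L'=\{x=0\}$, such that $x$ is positively oriented on $L$. All intersection signs agree, so we can orient $L'$ to make $y$ positively oriented at every point of $P$.

Choose Weinstein neighbourhoods of $L$ and $L'$ which, in these charts, identify $(x,y)$ with $y\,dx\in T^*_xL$ and with $-x\,dy\in T^*_yL'$. Give $L$ and $L'$ product metrics, nonpositively curved on $N$ and unit round on the spheres. Let $\rho,\rho'$ be the fibre norms, and put $U_r=\{\rho<r\}$ and $U'_r=\{\rho'<r\}$.

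Let $\chi_0$ be a cutoff in each chart, equal to $1$ near $0$. The forms
$$\lambda_{\rm can}-d\big(\tfrac12\chi_0(x)\,x\cdot y\big)\ \text{ near }L,\qquad \lambda'_{\rm can}+d\big(\tfrac12\chi_0(y)\,x\cdot y\big)\ \text{ near }L' \tag{1}$$
both equal $\frac12(y\,dx-x\,dy)$ near $P$. They define a primitive $\lambda$ of $\omega$ on a compact neighbourhood $W$ of $L\cup L'$ with smooth boundary. Extend $\lambda$ to a 1-form on $M$. Its pullbacks to $L$ and $L'$ vanish, so the vector field $Z$ defined by $\iota_Z\omega=\lambda$ is tangent to both.

Fix a smaller compact neighbourhood $W_0\subset\operatorname{int}W$ of $L\cup L'$. Call $H$ **admissible** if, outside $W_0$, it has the form $c(t)+h$ with $h$ autonomous and $\|dh\|_{C^1}<\eta$. The small constant $\eta$ is fixed in the next lemma. Admissibility is a convex condition, and we use linear homotopies.

From now on an *orbit of $H$* means a 1-periodic orbit $\gamma$ of $H^{(p)}$. Its *action* is
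$$\mathcal A(\gamma)=\int\gamma^*\lambda-\int_0^1H^{(p)}_t(\gamma(t))\,dt .$$

**Lemma 2.** *There are $\eta,\hbar>0$ with the following properties. Every orbit of an admissible Hamiltonian is constant or lies in $W$. Every Floer cylinder $u$ of a monotone homotopy of admissible Hamiltonians with $E(u)<\hbar$ satisfies*
$$E(u)=\mathcal A(\gamma_{\rm in})-\mathcal A(\gamma_{\rm out}).$$

*Proof.* Let $X$ be the vector field of $H^{(p)}$, with $H$ admissible. For any loop $\gamma$, put $e=\|\dot\gamma-X(\gamma)\|_{L^2}$. We claim that
$$|X(\gamma(t))|\le Ce\quad\text{whenever }\gamma(t)\notin W, \tag{2}$$
with $C$ independent of $H$ and $\gamma$.

Choose $\delta_0>0$ so that $2\delta_0<\operatorname{dist}(W_0,M\setminus W)$ and every set of diameter at most $2\delta_0$ lies in one of finitely many fixed charts. Take $\eta$ so small that $|X|\le\delta_0$ outside $W_0$. Then (2) is clear if $e\ge\delta_0$.

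Suppose $e<\delta_0$ and $\gamma$ meets $M\setminus W$. The part of $\gamma$ outside $W_0$ has length less than $2\delta_0$. So $\gamma$ avoids $W_0$ and lies in a chart. Put $a=\max_t|X(\gamma(t))|$. In the chart $\int\dot\gamma=0$, so the mean of $X(\gamma(t))$ has norm at most $Ce$. Its oscillation is at most $C\eta(e+a)$. Thus $a\le Ce+C\eta(e+a)$, which gives (2) for small $\eta$. The case $e=0$ gives $a=0$, which is the assertion about orbits.

Now let $\alpha$ be a closed 2-form vanishing on $W$. Floer's equation gives $|\partial_tu-X|=|\partial_su|$. Applying (2) to each loop $u(s,\cdot)$, we get
$$\Big|\int u^*\alpha\Big|\le C\|\alpha\|_{C^0}\int|\partial_su|^2\le C\|\alpha\|_{C^0}E(u).$$
The ends of $u$ are constant or lie in $W$, so $u$ defines a class in $H_2(M,W;\mathbb Z)$. Apply the estimate to finitely many forms representing an integral basis of $H^2(M,W;\mathbb R)$. If $\hbar$ is small, the resulting integers have absolute value less than $1$, so they vanish. Hence the class of $u$ is torsion, and $\int u^*(\omega-d\lambda)=0$. Stokes' theorem finishes the proof. ∎

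We also take $\hbar$ smaller than the area of every nonconstant holomorphic sphere.

### Action windows

Let $H$ be generic and admissible, and let $0\le b-a\le\hbar$. Define $HF^{(a,b]}(H)$ to be the homology of the $\mathbb Q$-span of the orbits with action in $(a,b]$, where only cylinders of energy less than $\hbar$ are counted.

By Lemma 2, modulo $q^\hbar$ all our operations preserve the weight $\mathcal A(\gamma)+s$ of a monomial $q^s\gamma$. Therefore
$$\mathsf F_\hbar(H)=\bigoplus_{b\in\mathbb R}HF^{(b-\hbar,b]}(H), \tag{3}$$
compatibly with $R$ and with continuation. Multiplication by $q^s$ is the natural map that shifts each window up by $s$.

For non-generic admissible $H$, define $HF^{(a,b]}(H)$ as the direct limit over generic admissible $K<H$. Let $\operatorname{Spec}H$ be the set of actions of orbits. It is compact, upper semicontinuous in $H$, and nowhere dense by the usual Sard argument. The windows have the usual properties.

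**(W1)** For $a<b<c$ with $c-a\le\hbar$ there is a natural exact triangle $HF^{(a,b]}\to HF^{(a,c]}\to HF^{(b,c]}$. If $[a,b]\cap\operatorname{Spec}H=\emptyset$, then $HF^{(a,b]}(H)=0$.

**(W2)** If $H_s$ is an increasing family with $a,b\notin\operatorname{Spec}H_s$ for all $s$, then continuation is an isomorphism on $HF^{(a,b]}$. If $a,b\notin\operatorname{Spec}H$, any nearby generic admissible Hamiltonian computes $HF^{(a,b]}(H)$.

For (W2), take $s'>s$ close to $s$ and use $H_s\le H_{s'}\le H_s+\delta\le H_{s'}+\delta$. Both double composites are small shifts of the window, and these are isomorphisms by (W1).

### The direct limit

Fix a smooth $\beta\ge0$ on $\mathbb R/\mathbb Z$, supported in $(0,\frac12)$, with integral $1$. For functions $F,G$ on $M$ put
$$(F*G)_t=\beta(t)F+\beta(t-\tfrac12)G .$$
This Hamiltonian generates $\varphi^1_G\varphi^1_F$.

Let $\mathcal D$ be the set of generic admissible $K$ such that $K<F*G$ for some smooth $F,G$ with $F|_L\le0$ and $G|_{L'}\le0$. We may always increase $F$ and $G$ to make them constant outside $W_0$. Because the inequality is strict, approximating maxima by smooth functions shows that $\mathcal D$ is directed. Define
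$$V_E=\varinjlim_{K\in\mathcal D}\mathsf F_E(K),\qquad V^{(a,b]}=\varinjlim_{K\in\mathcal D}HF^{(a,b]}(K).$$
If $H$ is admissible and $H\le F*G$ for such $F,G$, there is a natural map $HF^{(a,b]}(H)\to V^{(a,b]}$.

## 4. Classes of negative action die

**Lemma 3.** *If $a<b<0$ and $b-a\le\hbar$, then $V^{(a,b]}=0$.*

*Proof.* Let $K\in\mathcal D$. Choose $\delta\in(0,1)$ and $F_0,G_0$, nonpositive on $L,L'$ respectively, with $K<F_0*G_0-2\delta$. Choose $S>1$ with $Sb/2+p<a$, and $\delta'>0$ with $S\delta'\max\beta\le\delta$.

Let $\psi_s$ be the flow of $Z$ at time $\log s$. Take $r$ so small that:

- $\psi_s(U_r\cup U'_r)\subset W_0$ for $1\le s\le S$;
- $F_0\le\delta/\max\beta$ on $U_r$, and $G_0\le\delta/\max\beta$ on $U_r'$.

Since $Z$ is tangent to $L$, we have $|d\rho(Z)|\le C\rho$. Choose a positive function $F$ of $\rho$ that equals $\delta'$ near $L$, equals a constant at least $\max F_0$ outside $U_r$, and satisfies $|d\log F/d\log\rho|\le1/C$. This is possible because $\log\rho$ ranges over a half-line. Then $dF(Z)\le F$. Choose $G$ in the same way. We have $K<F*G-\delta$.

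For $1\le s\le S$ put
$$F_s=sF\circ\psi_s^{-1},\qquad G_s=sG\circ\psi_s^{-1},\qquad H_s=F_s*G_s-\delta .$$
This family is admissible. It is increasing, since $\partial_sF_s=(F-dF(Z))\circ\psi_s^{-1}\ge0$. Also $H_S\le(F_S-S\delta')*(G_S-S\delta')$, and these two functions vanish on $L$ and $L'$ respectively. So it suffices to show that $HF^{(a,b]}(H_1)\to HF^{(a,b]}(H_S)$ is zero.

On $U_r\cup U'_r$ we have $\psi_s^*\lambda=s\lambda$. Thus $\psi_s$ conjugates the flow of $F*G$ to that of $F_s*G_s$, and
$$\operatorname{Spec}H_s=s\operatorname{Spec}(F*G)+p\delta .$$
Pick $c_0\in(b,b/2)\setminus\operatorname{Spec}(F*G)$, and put $c(s)=sc_0+p\delta$. Then $c(s)\notin\operatorname{Spec}H_s$, $c(1)>b$ and $c(S)<a$. Let $b(s)$ be the point of $[a,b]$ nearest to $c(s)$.

Choose $1=s_0<\dots<s_l=S$ so that $[c(s_{i+1}),c(s_i)]$ misses $\operatorname{Spec}H_{s_{i+1}}$. By (W1), the map
$$HF^{(a,b(s_{i+1})]}(H_{s_{i+1}})\to HF^{(a,b(s_i)]}(H_{s_{i+1}})$$
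is an isomorphism. By induction, the image of $HF^{(a,b]}(H_1)$ in $HF^{(a,b]}(H_{s_i})$ lies in the image of $HF^{(a,b(s_i)]}(H_{s_i})$. For $i=l$ this last window is empty. ∎

## 5. Model Hamiltonians

### Chords

Choose a Killing field $Y$ on $L$ with $|Y|\le1$, a sum of small multiples of Hopf fields on the sphere factors. Let $\sigma$ be its time-one map. We choose $Y$ so that, for all $z,z'\in P$, the components of $\sigma(z)$ and $z'$ in each sphere factor are neither equal nor antipodal.

A **chord** of $L$ from $z\in P$ to $z'\in P$ is a covector $v\in T^*_zL$ with $\sigma(\exp_zv^\sharp)=z'$. Its length is $|v|$.

The Jacobian of the exponential map of $N$ is everywhere positive. On $S^k$ with $k$ odd it equals $(\sin\ell/\ell)^{k-1}\ge0$ at a vector of length $\ell$, and it vanishes only if the endpoints are equal or antipodal. Hence:

$$\text{at each chord, the derivative of } v^\sharp\mapsto\sigma(\exp_zv^\sharp)\text{ is invertible and preserves orientation.} \tag{4}$$

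This is the purpose of the even type hypothesis. By (4), there are finitely many chords of bounded length. There are infinitely many chords from $z$ to $z$, since any two points of $L$ are joined by infinitely many geodesics. We make the same choices on $L'$.

A **word** is a closed chain $(v_1,v_1',\dots,v_p,v_p')$ of chords, alternately of $L$ and $L'$, each starting where the previous one ends. The group $\mathbb Z/p$ acts on words by cyclic shift. Some words are not fixed: use two different chords from $z$ to $z$.

### The Hamiltonians

Fix a smooth concave nondecreasing function $k$ on $[0,\infty)$ with $k(s)=s-s^2/2$ for $s\le\frac12$ and $k$ constant for $s\ge1$. Then $sk'-k\le-s^2/8$ on $[0,1]$. Fix also a cutoff $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

Let $\mu$ be large and not the length of a chord of $L$ or $L'$. Put
$$r=\mu^{-1/2},\qquad g(\rho)=\mu r\,k(\rho/r).$$
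Choose $\nu\in(0,1)$ such that no chord has length in $[\mu-4\nu,\mu]$. Let $\mathrm m(a,b)$ be smooth, nondecreasing in each variable, equal to $\min(a,b)$ when $|a-b|\ge\nu$, and between $\min(a,b)-\nu$ and $\min(a,b)$ everywhere.

For small $\varepsilon>0$ define $f$ by
$$f(0)=0,\qquad f'(\rho)=\mathrm m\big(\rho/\varepsilon,\ g'(\rho)\big).$$
Then $f=\rho^2/2\varepsilon$ near $0$, $\ 0\le f'\le g'\le\mu$, and $g-O(\varepsilon)\le f\le g$. In this section, constants in $O(\cdot)$ may depend on $\mu$, while constants $C$ do not. For a covector $\xi\in U_r$ put
$$F_{\mu,\varepsilon}(\xi)=f(\rho)+\chi(\rho/r)\,\xi(Y),$$
and extend by a constant to $M$. Define $G_{\mu,\varepsilon}$ likewise near $L'$, and set $H_{\mu,\varepsilon}=F_{\mu,\varepsilon}*G_{\mu,\varepsilon}$. We record three properties.

**(H1)** $H_{\mu,\varepsilon}$ increases as $\varepsilon$ decreases.

**(H2)** Each $K\in\mathcal D$ satisfies $K<H_{\mu,\varepsilon}$ if $\mu$ is large and then $\varepsilon$ is small. Indeed, as $\varepsilon\to0$, $F_{\mu,\varepsilon}$ converges uniformly to a nonnegative function that is at least $\frac38\sqrt\mu$ outside $U_r$.

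**(H3)** If $\bar\mu$ is large compared with $\mu$ and then $\varepsilon$ is small, we have $H_{\mu,\varepsilon}\le H_{\bar\mu,\varepsilon}$. To see this, use bars for the data of $\bar\mu$. On $\{\rho\le\bar r/2\}$ both cutoffs equal $1$. There $f'\le\min(\rho/\varepsilon,\mu)$, while $\bar f'$ either equals $\rho/\varepsilon$ or is at least $\bar\mu/2-2$. Elsewhere $F_{\bar\mu,\varepsilon}\ge\frac38\sqrt{\bar\mu}-1\ge\max F_{\mu,\varepsilon}$.

An orbit of $H_{\mu,\varepsilon}$ consists of $2p$ *passages*, alternately along the flows of $F_{\mu,\varepsilon}$ and $G_{\mu,\varepsilon}$, joined at $2p$ *corners*. Since $Y$ is Killing, $\rho$ is constant on each $F$-passage in $U_r$. We call this value its *radius*, and similarly for $G$-passages.

**Lemma 4.** *Let $\mu$ be large, then $\delta>0$ sufficiently small, then $\varepsilon$ sufficiently small. The orbits of $H_{\mu,\varepsilon}$ with action at least $-\delta$ correspond bijectively and $\mathbb Z/p$-equivariantly to the words whose chords have length less than $\mu$. These orbits have action $O(\varepsilon)$, and their radii lie in the interior of the range where $f=\rho^2/2\varepsilon$. They are all nondegenerate, with Lefschetz sign $(-1)^{n(p+1)}$.*

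*Proof.* **Step 1: the radii are small.** Apart from the exact term in (1), an $F$-passage in $U_r$ contributes to the action
$$\rho f'-f+\frac\rho r\,\chi'(\rho/r)\,\xi(Y)\ \le\ -\Big(\frac\mu8-C\Big)\frac{\rho^2}{r}+O(\varepsilon).$$
The exact term contributes at most $Cr$. An $F$-passage outside $U_r$ is stationary and contributes at most $-\frac38\sqrt\mu+O(\varepsilon)$. The same estimates hold for $G$.

So for large $\mu$, an orbit of action at least $-\delta\geq -1$ has all its $F$-passages in $U_r$ and all its $G$-passages in $U'_r$. Its corners then lie in $U_r\cap U_r'$, near $P$. Let $\rho_*$ be its largest radius. The exact terms add up to a sum of terms $\pm x\cdot y$ at the corners, which is at most $C\rho_*^2$. For large $\mu$ we conclude that
$$-\delta\le\mathcal A\le-\rho_*^2+O(\varepsilon).$$
Thus $\rho_*$ is as small as we like when $\delta$ and $\varepsilon$ are small. In particular, $\chi=1$ and $g'\ge\mu-\nu$ at all the radii.

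**Step 2: the radii are $O(\varepsilon)$.** The effect of an $F$-passage on base points is to follow a geodesic of length $f'(\rho)\le\mu$ and then apply $\sigma$. It starts and ends within $C\rho_*$ of $P$. By compactness, $f'(\rho)$ is close to the length of a chord, so $f'(\rho)<\mu-3\nu$. The definition of $\mathrm m$ now gives
$$\rho/\varepsilon<\mu-2\nu\le g'(\rho)-\nu .$$
So $f$ is exactly quadratic up to and slightly beyond this radius. The same holds for $G$-passages.

**Step 3: the bijection.** Write the corners as $(x,y)=\varepsilon(a_i,b_i)$, for $i\in\mathbb Z/2p$. By Step 2, $a_i$ and $b_i$ are bounded. Let $\Psi$ be the time-one map of $\frac12|v|^2+v(Y)$ on $T^*L$, and $\Psi'$ its analogue on $T^*L'$. In the charts, the orbit equations are, for odd $i$,
$$\Psi(\varepsilon a_{i-1},b_{i-1})=(\varepsilon a_i,b_i),\qquad \Psi'(\varepsilon b_i,-a_i)=(\varepsilon b_{i+1},-a_{i+1}).$$
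At $\varepsilon=0$ these $2p$ equations decouple, since each unknown occurs in exactly one of them. Their solutions are the words, and they are nondegenerate solutions by (4). Compactness and the implicit function theorem give the equivariant bijection. The actions are $O(\varepsilon)$ by the formula in Step 1.

**Step 4: the sign.** In the coordinates $(x,y)$, the derivatives of an $F$-passage and of a $G$-passage are
$$\varepsilon^{-1}\begin{pmatrix}0&B\\0&0\end{pmatrix}+O(1),\qquad \varepsilon^{-1}\begin{pmatrix}0&0\\-B'&0\end{pmatrix}+O(1).$$
By (4) and our choice of oriented charts, $\det B>0$ and $\det B'>0$. Hence the linearized return map $\Phi$ satisfies
$$\varepsilon^{2p}\Phi\longrightarrow\begin{pmatrix}0&0\\0&Q\end{pmatrix},\qquad Q=(-B_p'B_p)\cdots(-B_1'B_1).$$
So $n$ eigenvalues of $\Phi$ are asymptotic to those of $\varepsilon^{-2p}Q$. Since $\Phi$ is symplectic, the other $n$ are their reciprocals, and these tend to $0$. Therefore $\det(1-\Phi)$ is nonzero and has the sign of $\det(-Q)$, which is $(-1)^{n(p+1)}$. ∎

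We normalize the $\mathbb Z/2$-grading so that these orbits are **even**.

## 6. Proof of Theorem A

**Proposition 5.** *Let $0<b-a\le\hbar$. If $0\notin[a,b]$, then $V^{(a,b]}=0$. If $a<0<b$, then $V^{(a,b]}$ is purely even, and $R$ acts nontrivially on it.*

*Proof.* By (H2), every class comes from some $H_{\mu,\varepsilon}$, and by (H1) we may decrease $\varepsilon$ freely. The first assertion is Lemma 3 when $b<0$. When $a>0$, it follows from Lemma 4 and (W1). Consequently the natural maps between the groups $V^{(a,b]}$ with $a<0<b$ are isomorphisms.

Now let $a<0<b$. For $\delta$ and $\varepsilon$ as in Lemma 4, all generators in the window $(-\delta,b]$ are even, so the differential vanishes. Thus $HF^{(-\delta,b]}(H_{\mu,\varepsilon})$ has the words as a basis. An odd class in $HF^{(a,b]}(H_{\mu,\varepsilon})$ therefore maps to zero in $V^{(-\delta,b]}\cong V^{(a,b]}$. So $V^{(a,b]}$ is purely even.

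By (F2) and (F3), $R$ sends a word to plus or minus its cyclic shift, plus words of smaller action. For large $\mu$ some word is not shift-invariant. So $R\ne1$ on $HF^{(-\delta,b]}(H_{\mu,\varepsilon})$, and it suffices to show that this group injects into $V^{(-\delta,b]}$.

By (H1)–(H3), a class in the kernel is killed by a composite
$$HF^{(-\delta,b]}(H_{\mu,\varepsilon})\to HF^{(-\delta,b]}(H_{\mu,\bar\varepsilon})\to HF^{(-\bar\delta,b]}(H_{\mu,\bar\varepsilon})\to HF^{(-\bar\delta,b]}(H_{\bar\mu,\bar\varepsilon}).$$
Here $\bar\mu$ is large, and $\bar\delta\le\delta$ and $\bar\varepsilon\le\varepsilon$ are so small that Lemma 4 applies to both $\mu$ and $\bar\mu$. The first map is an isomorphism by (W2), and the second by (W1).

The two Hamiltonians in the third map agree near the graphs of the orbits generating its source, because both profiles are $\rho^2/2\bar\varepsilon$ there. Make them generic by perturbing the smaller one downwards and the larger one upwards, away from the graphs of their orbits in the window. By (F2), the map sends each word to itself plus words of smaller action. It is therefore injective. ∎

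We now pass from energy $\hbar$ to arbitrary energy. Call a $\Lambda_0$-module **negligible** if it is killed by $q^s$ for every $s>0$. Subquotients and extensions of negligible modules are negligible.

**Proposition 6.** *Let $E=l\hbar$, with $l\ge2$ an integer. Then $q^{E-\hbar}(R-1)V_E\ne0$.*

*Proof.* By (3) and Proposition 5, the odd part of $V_\hbar$ is supported in at most two weights, $0$ and $\hbar$. Multiplication by $q^s$ shifts weights by $s$, so this odd part is negligible.

For each of the free complexes $\mathsf C=CF(K^{(p)})$ there are short exact sequences
$$0\to \mathsf C/q^{E-\hbar}\xrightarrow{q^\hbar}\mathsf C/q^E\xrightarrow{\ \pi\ }\mathsf C/q^\hbar\to0,$$
$$0\to \mathsf C/q^{\hbar}\xrightarrow{\ \iota\ }\mathsf C/q^E\to \mathsf C/q^{E-\hbar}\to0,$$
where $\iota\pi=q^{E-\hbar}$. They give $R$-equivariant long exact sequences in the direct limit. By induction on $l$, the odd part of every $V_{l\hbar}$ is negligible. The connecting maps change parity. Hence, on even parts, both the cokernel of $\pi:V_E\to V_\hbar$ and the kernel of $\iota:V_\hbar\to V_E$ are negligible.

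Choose $\mathbf x\in V^{(-\hbar/2,\hbar/2]}\subset V_\hbar$ with $(R-1)\mathbf x\ne0$, and put $s=\hbar/8$. After a shift by $2s$ the window still contains $0$ in its interior, so
$$q^{2s}(R-1)\mathbf x\ne0 .$$
Since the even cokernel of $\pi$ is negligible, $q^s\mathbf x=\pi(\mathbf y)$ for some $\mathbf y\in V_E$. Then
$$q^{E-\hbar}(R-1)\mathbf y=\iota\big(q^s(R-1)\mathbf x\big).$$
If this vanished, $q^s(R-1)\mathbf x$ would lie in a negligible module and would be killed by $q^s$. That is a contradiction. ∎

*Proof of Theorem A.* Fix $E=l\hbar$, and represent the class $\mathbf y$ above in $\mathsf F_E(K)$ for some $K\in\mathcal D$. The functions $F,G$ of the theorem are positive off $L,L'$. So $K<(\tau F)*(\tau G)$ for all large $\tau$.

For such $\tau$, choose a generic $H$ with $K<H<(\tau F)*(\tau G)$ and $d(\varphi_H^1,\varphi_\tau)<1$. This $H$ lies below an element of $\mathcal D$, so $\mathsf F_E(K)\to V_E$ factors through $\mathsf F_E(H)$. Hence $w(\varphi^1_H)\ge E-\hbar$. By Lemma 1, for all large $j$,
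$$d(\varphi_\tau,\mathrm{Pow}_{p^j})\ge\frac{E-\hbar}{2p}-1 .$$
Since $E$ is arbitrarily large, the theorem follows. ∎

## 7. Proof of Corollary B

We find an even pair in each case. Case 2 and the case of two tori are immediate.

**Case 1.** A Riemann surface $L$ of genus at least two has a holomorphic 1-form with simple zeros. Its real part is closed and has $2\,\mathrm{genus}(L)-2>0$ zeros, all nondegenerate of index $-1$. Let $L'$ be the graph of a small multiple of this form in a Weinstein neighbourhood.

**Case 3.** We prove slightly more. Let $L_0$ be a Lagrangian of even type that carries a nowhere vanishing closed 1-form. Suppose it meets a Lagrangian sphere $S$ transversally in one point $z_0$. Push $L_0$ off itself along the form. This gives a disjoint copy $L_1$ meeting $S$ transversally in one point $z_1\ne\pm z_0$.

Choose a Weinstein neighbourhood of $S$ in which $L_0,L_1$ are the cotangent fibres over $z_0,z_1$. The model Dehn twist $\tau_S$ moves a covector by the normalized geodesic flow, through an angle that decreases from $\pi$ to $0$ as the length of the covector grows. Choose this angle function with nonzero derivative wherever its value lies in $(0,\pi)$. Then $\tau_S(L_0)$ meets $L_1$ transversally in exactly one point, corresponding to the minimizing geodesic from $z_0$ to $z_1$. This is an even pair.

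**Case 4.** We first construct affine models in $\mathbb C^{n+1}$ with its standard form.

*Odd $n$.* Consider the smooth cubic
$$x_1^2+\dots+x_n^2+w^3-w=0 .$$
It contains the Lagrangian spheres given by $\{x\in\mathbb R^n,\ w\in[0,1]\}$ and $\{x\in i\mathbb R^n,\ w\in[-1,0]\}$. Each is the boundary of a convex body in a Lagrangian linear subspace. They meet only at the origin, and transversally there.

*Even $n$.* Put $g=x^2+w^3-w$, with $x,w\in\mathbb C$. For small $t>0$ consider the smooth hypersurface
$$g^2-v_1^2-\dots-v_{n-1}^2=t. \tag{5}$$
Its real points with $w>0$ and $g+\sqrt{t+|v|^2}=0$ form the boundary of a convex body. This is a Lagrangian sphere $S$.

Now take $x=iy$ and $v=iv'$, with $y,w,v'$ real. Equation (5) becomes
$$(w^3-w-y^2)^2+|v'|^2=t .$$
The component $L_0$ surrounding the oval $\{y^2=w^3-w,\ -1\le w\le0\}$ is a Lagrangian $S^1\times S^{n-1}$. It has even type.

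The intersection $S\cap L_0$ is the single point with $x=0$, $v=0$, and $w$ the small positive root of $w-w^3=\sqrt t$. The tangent space of (5) there is $\{dw=0\}=\mathbb C^n$, and the tangent spaces of $S$ and $L_0$ are $\mathbb R^n$ and $i\mathbb R^n$. The argument of Case 3 gives an even pair.

*Lowering the degree.* The substitution $v_1=g+u$ turns $g^2-v_1^2$ into $-2ug-u^2$, so (5) becomes a quartic. Its only term of degree four is $-2uw^3$. If $n\ge4$, make a linear change so that $v_2^2+v_3^2=ab$, and substitute $a=a'+w^2$ and $b=b'-2uw$. Then
$$-ab=-a'b'+2a'uw-b'w^2+2uw^3,$$
so the equation becomes a cubic.

Thus there is a smooth hypersurface $\mathcal Z=\{\Pi=0\}$, of degree $4$ if $n=2$ and of degree $3$ if $n\ge4$, and a polynomial automorphism $\Theta$ taking $\mathcal Z$ to (5). So $\mathcal Z$ contains an even pair for the Kähler potential $|\Theta|^2$.

It also contains one for the standard potential $|z|^2$, by the following familiar argument. Choose $A$ with $|z|^2<A-1$ on the pair. Choose $c>0$ with $c|\Theta|^2<1$ on the ball $\{|z|^2\le A+3\}$. On that ball, take a regularized maximum of $c|\Theta|^2$ and $|z|^2-A$, and extend it by $|z|^2-A$. The result is strictly plurisubharmonic and equals $c|\Theta|^2$ near the pair. Its Kähler form on $\mathcal Z$ differs from the standard one by the differential of a compactly supported 1-form. Moser's theorem identifies the two forms.

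*Passing to projective hypersurfaces.* For every $n$ we now have a polynomial $\Pi$, of degree $3$ (or $4$ if $n=2$), whose smooth zero set $\mathcal Z$ contains an even pair for the standard form.

Choose a point of $Y$ and affine linear functions $z=(z_1,\dots,z_{n+1})$ that are local coordinates on $Y$, centred and unitary at that point. The equation $\Pi(z/\varepsilon)=0$ can be homogenized to any degree at least $\deg\Pi$. Near the point it cuts out $\varepsilon\mathcal Z$.

In the coordinates $z/\varepsilon$, the forms $\varepsilon^{-2}\omega$ converge smoothly on balls to the standard form, and so do suitable primitives. By Moser's argument near the compact pair, this hypersurface section contains an even pair in its smooth locus when $\varepsilon$ is small. The same holds for all nearby sections, and by Bertini's theorem some of these are smooth. Finally, smooth sections of a given degree form a connected family, so they are all symplectomorphic. ∎

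## 8. Proof of Theorem C

### Results used

Let $X$ be a closed symplectic manifold. We write $c(a,\cdot)$ for spectral invariants, with the conventions of [EP]. They are monotone in the Hamiltonian, subadditive under products, and satisfy $c(a+b,\cdot)\le\max(c(a,\cdot),c(b,\cdot))$. For a nonzero idempotent $e\in QH^{\rm ev}(X;\Lambda)$ and autonomous $H$, put $\zeta_e(H)=\lim c(e,kH)/k$. A compact set $A$ is *heavy* if $\zeta_1(H)\ge\min_AH$ for all $H$.

Let $SH(A)$ be relative symplectic cohomology in $X$, with coefficients in $\Lambda$. We use three published results.

- **Varolgunes [Va].** $SH$ is invariant under symplectomorphisms, $SH(\emptyset)=0$, and $SH(X)\cong H^*(X;\Lambda)$. The Mayer–Vietoris sequence is exact for preimages of compact sets under a smooth map whose components Poisson commute. This includes any map to a circle.
- **Mak–Sun–Varolgunes [MSV].** $A$ is heavy if and only if $SH(A)\ne0$.
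- **The Seidel representation** (see [Mc]). For each $\ell\in\pi_1\mathrm{Ham}(X)$ there is an invertible $S\in QH^{\rm ev}(X;\Lambda)$ with $c(a,\ell\tilde\varphi)=c(Sa,\tilde\varphi)$ for all $a$ and all $\tilde\varphi\in\widetilde{\mathrm{Ham}}(X)$.

### Step 1: choosing a cover

Choose a smooth map $\theta:M\to\mathbb R/\mathbb Z$ that is surjective on $\pi_1$. For $z\in\mathbb C^*$, let $b(z)$ be the total dimension of the cohomology of $M$ with coefficients in the pullback of the rank-one local system with monodromy $z$.

The twisted cellular differentials have entries in $\mathbb C[z^{\pm1}]$. Their ranks are constant off a finite set and can only drop on it. At $z=1$ the rank in degree zero does drop. So $b(z)$ equals a constant $b'<b(1)$ for all but finitely many $z$.

Let $X\to M$ be the $m$-fold cyclic cover induced by $\theta$, where $m$ is a large prime. Then
$$\dim H^*(X;\mathbb Q)=\sum_{z^m=1}b(z)=b(1)+(m-1)b'\not\equiv0\pmod m. \tag{6}$$
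Let $\hat\theta:X\to\mathbb R/m\mathbb Z$ be the lift of $\theta$, and let $\vartheta:X\to\mathbb R/\mathbb Z$ be its reduction.

### Step 2: every fibre of $\vartheta$ is heavy

Suppose $\vartheta^{-1}(s)$ is not heavy. Then some $H$ has $\zeta_1(H)<\min H$ on this fibre. The same inequality holds on $A=\vartheta^{-1}(I)$ for a small closed arc $I$ around $s$. So no compact subset of $A$ is heavy.

Let $B$ be the preimage of the complementary closed arc. Then $SH(A)=SH(A\cap B)=0$. The set $B$ is a disjoint union $B_1\sqcup\dots\sqcup B_m$ of preimages of arcs under $\hat\theta$, and the deck group permutes these transitively. Mayer–Vietoris gives
$$H^*(X;\Lambda)\cong SH(B)\cong\bigoplus_{i=1}^mSH(B_i)\cong SH(B_1)^{\oplus m}.$$
This contradicts (6).

### Step 3: choosing an idempotent

Write $1$ as a sum of primitive idempotents $e$ of the finite-dimensional commutative algebra $QH^{\rm ev}(X;\Lambda)$. For each of them, consider the closed set
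$$I_e=\{s\in\mathbb R/\mathbb Z:\ \zeta_e(f\circ\vartheta)\ge f(s)\text{ for all smooth }f\}.$$
These sets cover the circle. Otherwise there would be a point $s$ and functions $f_e$ with $\zeta_e(f_e\circ\vartheta)<0<f_e(s)$ for every $e$. Choose a smooth $f\le\min_ef_e$ with $f(s)>0$. Then
$$\zeta_1(f\circ\vartheta)\le\max_e\zeta_e(f\circ\vartheta)<0,$$
which contradicts Step 2.

So some $I_e$ contains a closed arc $J$ of positive length. Fix this $e$. For $f$ supported in the interior of $J$,
$$\zeta_e(f\circ\vartheta)+\zeta_e(-f\circ\vartheta)\ge\max f-\min f. \tag{7}$$

### Step 4: descending to $\mathrm{Ham}$

On $\widetilde{\mathrm{Ham}}(X)$ define
$$\Gamma(\tilde\varphi)=\lim_{k\to\infty}\frac{c(e,\tilde\varphi^k)+c(e,\tilde\varphi^{-k})}k .$$
The triangle inequality shows that $\Gamma$ is subadditive on commuting elements. It also gives
$$\Gamma(\tilde\varphi)\le c(1,\tilde\varphi)+c(1,\tilde\varphi^{-1}),$$
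and the right side is at most the Hofer length of any path representing $\tilde\varphi$.

Let $\ell$ be a loop, with Seidel element $S$. The algebra $e\,QH^{\rm ev}$ is local. So the eigenvalues of multiplication by $Se$ on it are Galois conjugate over the complete valued field $\Lambda$, and they all have the same valuation. Consequently
$$c(S^ke,\mathrm{id})+c(S^{-k}e,\mathrm{id})=o(k),$$
that is, $\Gamma(\ell)=0$. Loops are central, so $\Gamma$ descends to $\mathrm{Ham}(X)$. There it is a lower bound for both the Hofer norm and the spectral norm.

The orbits of a Hamiltonian loop are contractible (see [MS]). Hence every Hamiltonian path on $M$ from the identity to $\varphi^1_{f\circ\theta}$ lifts to a path on $X$ of the same length ending at $\varphi^1_{f\circ\vartheta}$. By (7),
$$d(\mathrm{id},\varphi^1_{f\circ\theta})\ge\max f-\min f\qquad\text{for all } f\in C^\infty_c(\operatorname{int}J).$$
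The reverse inequality is immediate. The map $f\mapsto\varphi^1_{f\circ\theta}$ is a homomorphism, because functions of $\theta$ Poisson commute. This is the required isometric embedding.

Finally, suppose $M$ is semipositive. Then regular Floer data lift to $X$. Sending a capped orbit to the sum of its lifts is an action-preserving chain map that takes the unit to the unit. So lifting does not increase the spectral norm, and the same lower bound holds for the spectral norm on $M$. ∎

## References

- [BX] S. Bai, G. Xu, *Integral Hamiltonian Floer theory: Foundations*, arXiv:2606.15847.
- [Ch] A. Chor, *Eggbeater dynamics on symplectic surfaces of genus 2 and 3*, Ann. Math. Québec (2024).
- [EP] M. Entov, L. Polterovich, *Rigid subsets of symplectic manifolds*, Compos. Math. 145 (2009).
- [GS] N. Grunder, B. Serraille, *A non-autonomous Hamiltonian diffeomorphism with roots of all orders*, arXiv:2502.06467.
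- [GV] Y. Groman, U. Varolgunes, *Locality of relative symplectic cohomology for complete embeddings*, Compos. Math. 159 (2023).
- [Kh] M. Khanevsky, *Hofer's distance between eggbeaters and autonomous Hamiltonian diffeomorphisms on surfaces*, arXiv:2205.15806.
- [Ma] P.-A. Mailhot, *The spectral diameter of a Liouville domain*, arXiv:2205.04618.
- [Mc] D. McDuff, *Monodromy in Hamiltonian Floer theory*, Comment. Math. Helv. 85 (2010).
- [MS] D. McDuff, D. Salamon, *Introduction to Symplectic Topology*, 3rd ed., Oxford, 2017.
- [MSV] C. Y. Mak, Y. Sun, U. Varolgunes, *A characterization of heaviness in terms of relative symplectic cohomology*, J. Topol. 17 (2024).
- [Pa] J. Pardon, *An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves*, Geom. Topol. 20 (2016).
- [PS16] L. Polterovich, E. Shelukhin, *Autonomous Hamiltonian flows, Hofer's geometry and persistence modules*, Selecta Math. 22 (2016).
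- [PS26] L. Polterovich, E. Shelukhin, *The space of equators has infinite Hofer's diameter*, arXiv:2610.31940.
- [PSS] L. Polterovich, E. Shelukhin, V. Stojisavljević, *Persistence modules with operators in Morse and Floer theory*, Mosc. Math. J. 17 (2017).
- [Sg] Y. Sugimoto, *Spectral spread and non-autonomous Hamiltonian diffeomorphisms*, arXiv:1805.01489.
- [Su] Y. Sun, *Spectral diameter of negatively monotone manifolds*, arXiv:2410.21416.
- [Us] M. Usher, *Hofer's metrics and boundary depth*, arXiv:1107.4599.
- [Va] U. Varolgunes, *Mayer–Vietoris property for relative symplectic cohomology*, Geom. Topol. 25 (2021).
- [Wa] Z. W. Wang, *Complexity of Hofer's geometry in higher dimensional manifolds*, arXiv:2512.10503.
- [Zh] J. Zhang, *p-cyclic persistent homology and Hofer distance*, arXiv:1605.07594.
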